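\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1}: #2.\ }

\title[Local observables of the $\nabla\varphi$ model]{Local observables of the $\nabla\varphi$ interface model: scaling dimensions and correlation asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

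\begin{document}
\begin{abstract}
We study arbitrary local observables of the $\nabla\varphi$ interface model on $\Z^d$, $d\ge2$, for any even, uniformly convex potential with bounded second derivative and any tilt. In a first, qualitative part we prove a compactness lemma for conditional expectations. It implies that every local observable has a scaling dimension, and that the dimensions and their multiplicities are those of the Gaussian free field. In a second, quantitative part we show that all rescaled correlation functions of local observables converge to correlation functions of Wick polynomials in the derivatives of the free field, and that every homogeneous polynomial occurs. This establishes the expected correspondence between lattice and continuum local fields without a small parameter. In particular, at zero tilt the covariances of even observables, such as the energy, are $O(|x|^{-2d})$, the square of the Delmotte--Deuschel bound, and we identify their leading term.
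\end{abstract}
\maketitle

\section{Introduction}
The object of this work is the Gibbs measure of a height function $\varphi:\Z^d\to\R$, $d\ge2$, whose gradients interact through a uniformly convex potential $V$. On large scales $\varphi$ is known to converge to a Gaussian free field. We ask what becomes of its \emph{local observables}, that is, of arbitrary functions of finitely many gradients. The renormalisation group predicts that each of them behaves at long distances like a Wick polynomial in the derivatives of the free field, and that all homogeneous polynomials arise in this way. We prove this prediction.

The argument has two parts. In the \emph{qualitative} part we attach to each local observable a scaling dimension, which measures how fast it forgets a distant boundary condition. We then determine all possible dimensions and their multiplicities. In the \emph{quantitative} part we identify the limit of every correlation function. For instance, if the tilt vanishes and $F$ is even, we obtain
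\begin{equation}\label{intro}
\Cov(F,\tau_xF)=2\operatorname{tr}\big[(M_F\nabla^2G(x))^2\big]+o(|x|^{-2d}),
\end{equation}
where $\tau_x$ is the shift, $M_F$ is a symmetric matrix, and $G$ is the Green function of the limiting field.

The correspondence between lattice and continuum local fields is a basic expectation in the theory of critical phenomena; see Hongler, Kyt\"ol\"a and Viklund \cite{HKV} for a mathematical discussion. For the two-dimensional discrete Gaussian free field, that is for quadratic $V$, it was established by Adame-Carrillo, Behera and Kyt\"ol\"a \cite{ABK} with discrete complex analysis. For small perturbations of a quadratic potential, rigorous renormalisation gives the decay of correlations and the scaling limit (Gaw\k{e}dzki and Kupiainen \cite{GK}), and accurate upper bounds for general observables (Brydges and Keller \cite{BK}).

Away from the perturbative regime, the main tool has been the Helffer--Sj\"ostrand representation. Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS} used it to prove the central limit theorem for linear statistics. Delmotte and Deuschel \cite{DD} proved the bound $|x|^{-d}$ for covariances of gradients; bounds of this order for a class of non-convex potentials were recently obtained by Buchholz, Cotar and Schweiger \cite{BCS}. Armstrong and Wu \cite{AW} made the homogenisation of the Helffer--Sj\"ostrand operator quantitative. Andres and Taylor \cite{AT} found the pointwise limit of the height covariance for $d\ge3$, and Deuschel and Rodriguez \cite{DR} the scaling limit of the squared height for $d=3$. To our knowledge, neither the classification of local observables nor the decay rate in \eqref{intro} was known without a smallness assumption.

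Our starting point is the idea with which Conlon, Giunti and Otto \cite{CGO} extended the Delmotte--Deuschel bounds to elliptic systems. Building on Bella, Giunti and Otto \cite[Lemma 4]{BGO}, they replace pointwise regularity theory by a compactness property of ensembles of solutions \cite[Lemmas 2 and 3]{CGO}. Caccioppoli's inequality alone forces the interior energy to be controlled by a few macroscopic linear functionals, so that the space of solutions is nearly finite-dimensional. We carry this principle over to the Gibbs measure itself. The role of a solution is played by the conditional expectation of an observable given the field outside a ball. We prove a Caccioppoli inequality for these conditional expectations, and deduce that they are nearly functions of finitely many macroscopic averages, uniformly in the scale. The central limit theorem then applies to them, however nonlinear the observable is.

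Several other ingredients have known origins. Martingale decompositions of this kind go back to Lu and Yau \cite{LY}, and conditioning on block averages is the two-scale method of \cite{GOVW}. The iteration over scales follows the compactness method of Avellaneda and Lin \cite{AL}. The linearisation of the flux is a Boltzmann--Gibbs principle in the sense of Brox and Rost \cite{BR}. In algebraic quantum field theory, pointlike fields have been derived from phase space conditions in a similar spirit \cite{Bo}.

We close with an example from statistical mechanics. The potential $V(t)=\frac12t^2-z\cos t$ is the sine-Gordon transform of a lattice dipole gas, and it is uniformly convex for $|z|<1$. The density of dipoles corresponds to the even observable $\cos\nabla_i\varphi$. Thus \eqref{intro} gives the van der Waals form of the density correlations throughout this range of activities.

\section{Notation and setting}\label{sec:setting}

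{\bf Gibbs measure.} Let $d\ge2$, $u\in\R^d$, and let $V\in C^2(\R)$ be even with $\lambda\le V''\le\lambda^{-1}$ for some $\lambda>0$. A configuration is a function $\varphi:\Z^d\to\R$ modulo additive constants. We set $\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$ and, formally,
\[
H(\varphi)=\sum_{x\in\Z^d}\sum_{i=1}^dV\big(u_i+\nabla_i\varphi(x)\big).
\]
Let $\mu$ be the Funaki--Spohn state \cite{FS}, the limit of the Gibbs measures of $H$ on large tori, and let $\langle\cdot\rangle$ be its expectation. It is shift-invariant with $\langle\nabla\varphi\rangle=0$; the interface of tilt $u$ is $u\cdot x+\varphi(x)$.

We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$, $\|\cdot\|=\|\cdot\|_2$, and $\tau_xF(\varphi)=F(\varphi(x+\cdot))$. For $A\subset\Z^d$, the $\sigma$-algebra $\cF(A)$ is generated by the differences $\varphi(x)-\varphi(y)$ with $x,y\in A$. Constants in $\lesssim$ may depend on $d,V,u$ and on fixed observables, test functions and exponents, but never on the scale or on the variable function $f$.

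We use three known facts.

\smallskip
(F1) \emph{Gibbs property} \cite{FS}. For finite $\Lambda$, given $\cF(\Lambda^c)$ the heights in $\Lambda$ have density proportional to $e^{-H_\Lambda}$, where $H_\Lambda$ collects the terms of $H$ that involve $\Lambda$.

\smallskip
(F2) \emph{Log-concavity} \cite{BrL,BoL}. Let $e^{-W}$ be a probability density on a Euclidean space, where $W$ may take the value $+\infty$. Suppose that $W-\frac12\mathfrak q$ is convex for a positive definite quadratic form $\mathfrak q$. With $|Dh|_{\mathfrak q}=\sup\{\partial_\psi h:\mathfrak q(\psi)\le1\}$, locally Lipschitz functions satisfy
\[
\Var(h)\le\int|Dh|_{\mathfrak q}^2e^{-W},\qquad \Ent(h^2)\le2\int|Dh|_{\mathfrak q}^2e^{-W}.
\]
Moreover the centred $L^p$ norms of $h$ are at most $C_p\sup|Dh|_{\mathfrak q}$.

This applies to the measures in (F1), with $\mathfrak q(\psi)=\lambda\sum|\nabla\psi|^2$. It also applies to the law under $\mu$ of the restriction of $\varphi$ to a box, with the sum taken over the bonds of the box. Indeed, the required convexity holds on the torus by Pr\'ekopa's theorem and is preserved in the limit. In particular, if $g$ is a Lipschitz function of $\nabla\varphi(0)$ with mean zero and $w$ has finite support, then
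\begin{equation}\label{conc}
\Big\|\sum_xw(x)\tau_xg\Big\|_p\lesssim|w|_{\ell^2}\qquad(p<\infty).
\end{equation}

(F3) \emph{Central limit theorem} \cite{NS,GOS}. A \emph{test function} is a compactly supported $\kappa\in L^2(\R^d)$ with $\int\kappa=0$. There is a symmetric positive definite matrix $\bar a$ with the following property. Let $L=-\nabla\cdot\bar a\nabla$, let $G$ be its fundamental solution, and let $X$ be the centred Gaussian process with $\E[X(\kappa)X(\kappa')]=\int\kappa\,(G*\kappa')$. Then for $w\in C_c^\infty(\R^d)^d$ the sum $R^{-d/2}\sum_xw(x/R)\cdot\nabla\varphi(x)$ converges in law to $X(-\nabla\cdot w)$ as $R\to\infty$.

\smallskip
We put
\[
X_R(\kappa)=R^{\frac d2-1}\int\kappa(y)\,\varphi(\lfloor Ry\rfloor)\,dy,\qquad \kappa^{(s)}(y)=s^{-\frac d2-1}\kappa(y/s).
\]
Then $X_{sR}(\kappa)=X_R(\kappa^{(s)})$, and the law of $X$ is invariant under $\kappa\mapsto\kappa^{(s)}$. For supports in a fixed ball, (F2) and Poincar\'e's inequality give $\|X_R(\kappa)\|_p\lesssim\|\kappa\|_{L^2}$. By density, (F3) therefore takes the following form, which is the one we use. If $\kappa_R\to\kappa$ in $L^2$ with supports in a fixed ball, then $X_R(\kappa_R)\to X(\kappa)$ in law, jointly for finitely many such families, and with all moments. If $q$ is a polynomial in finitely many $X(\kappa)$, then $q_R$ denotes the same polynomial in the $X_R(\kappa)$.

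\medskip
{\bf Local observables.} Let $|y|_*=c\,(y\cdot\bar a^{-1}y)^{1/2}$, with $c>0$ such that $|e_i|_*\le1$ for all $i$. Set $B_r=\{|y|_*<r\}$ and $\Lambda_r=B_r\cap\Z^d$. The outer vertex boundary $\partial\Lambda_r$ is contained in $\Lambda_{r+1}\setminus\Lambda_r$. We define
\[
\cI_r=\cF(\Lambda_r\cup\partial\Lambda_r),\qquad P_r=\langle\,\cdot\mid\cF(\Lambda_r^c)\rangle .
\]
A \emph{local observable} is a function that is $\cI_r$-measurable for some $r$ and lies in $L^p(\mu)$ for all $p<\infty$. No smoothness is required. We denote the space of local observables by $\cA$.

By (F1), if $F$ is $\cI_r$-measurable, then $P_rF$ is $\cF(\partial\Lambda_r)$-measurable. Suppose that $F_1,\dots,F_n$ are $\cI_r$-measurable, that the sets $x_k+\Lambda_{r+1}$ are disjoint, and that $\Theta$ depends only on sites outside these sets. Conditioning on one factor at a time gives
\begin{equation}\label{markov}
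\Big\langle\Theta\prod_k\tau_{x_k}F_k\Big\rangle=\Big\langle\Theta\prod_k\tau_{x_k}P_rF_k\Big\rangle .
\end{equation}

\medskip
{\bf Continuum fields.} Let $p_1,p_2,\dots$ be a basis of the $L$-harmonic polynomials vanishing at $0$, consisting of homogeneous polynomials that are orthogonal in $L^2(B_1)$. Let $m_j$ be the degree of $p_j$. A function $h$ that is $L$-harmonic near $0$ expands as $h(0)+\sum_jY_j(h)p_j$. Here $Y_j$ is a constant-coefficient differential operator of order $m_j$, evaluated at $0$.

The space of \emph{continuum fields} is $\cW=\R[Y_1,Y_2,\dots]$. It consists of the polynomials in the derivatives of the field, modulo the field equation. We give $Y_j$ the dimension $\Delta_j=\frac d2+m_j-1$, and a monomial $Y^I$ the dimension $\Delta_I=\sum_jI_j\Delta_j$. The set of dimensions is
\[
\cS=\{0\}\cup\{n\tfrac d2+k:\ n\ge1,\ k\ge0\}\qquad(n,k\in\Z).
\]
For $\Delta\in\cS$ we let $\Delta^+\ge\Delta+\frac12$ be the next element of $\cS$. The span $\cW_\Delta$ of the monomials of dimension $\Delta$ is finite-dimensional.

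Let $\Phi_k\in\cW$, and let $y_k$ be distinct points outside the supports of the test functions $\kappa_l$. The correlation $\E[\prod_k\Phi_k(y_k)\prod_lX(\kappa_l)]$ is defined by Wick's rule. The covariance $G$ is differentiated as prescribed by the $Y_j$, and contractions within one $\Phi_k$ are omitted.

\section{Main result and remarks}

\begin{theorem}\label{T}
Let $d\ge2$, and let $V$ and $u$ be as in Section \ref{sec:setting}.
\begin{itemize}
\item[(a)] For every $F\in\cA$ the limit
\[
\Delta(F)=-\lim_{R\to\infty}\frac{\log\|P_RF\|}{\log R}
\]
exists and belongs to $\cS\cup\{\infty\}$. If it is finite, then for $2\le p<\infty$ and $R\ge1$ the norm $\|P_RF\|_p$ is comparable to $R^{-\Delta(F)}$.
\item[(b)] For $\Delta\in\cS$ let $\cA_\Delta=\{F\in\cA:\Delta(F)\ge\Delta\}$. There are linear maps $\Phi_\Delta:\cA_\Delta\to\cW_\Delta$, surjective and with kernel $\cA_{\Delta^+}$, that have the following property. Let $D_k\in\cS$ and $F_k\in\cA_{D_k}$ for $k=1,\dots,n$. Let $x_k\in\Z^d$ depend on $N$, with $x_k/N\to y_k$ as $N\to\infty$. Assume that the $y_k$ are distinct and lie outside the supports of the test functions $\kappa_1,\dots,\kappa_m$, where $m\ge0$. Then
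\begin{equation}\label{limit}
N^{\sum_kD_k}\Big\langle\prod_k\tau_{x_k}F_k\prod_lX_N(\kappa_l)\Big\rangle\longrightarrow
\E\Big[\prod_k\Phi_{D_k}(F_k)(y_k)\prod_lX(\kappa_l)\Big].
\end{equation}
\end{itemize}
\end{theorem}

\begin{corollary}\label{C1}
Let $F,F'\in\cA$.
\begin{itemize}
\item[(i)] There are vectors $v_F,v_{F'}\in\R^d$ such that
\[
\Cov(F,\tau_xF')=-(v_F\cdot\nabla)(v_{F'}\cdot\nabla)G(x)+o(|x|^{-d}).
\]
For $F=\nabla_i\varphi(0)$ we have $v_F=e_i$.
\item[(ii)] If $u=0$ and $F,F'$ are even in $\varphi$, there are symmetric matrices $M_F,M_{F'}$ such that
\[
\Cov(F,\tau_xF')=2\operatorname{tr}\big[M_F\nabla^2G(x)M_{F'}\nabla^2G(x)\big]+o(|x|^{-2d}).
\]
Every symmetric matrix occurs as $M_F$. In particular, for some even $F$ the covariance $\Cov(F,\tau_xF)$ is comparable to $|x|^{-2d}$ for large $x$.
\end{itemize}
\end{corollary}

\begin{corollary}\label{C2}
For $1\le r\le R$, $f\in L^2(\cI_r)$ and $f'\in L^2(\cF(\Lambda_R^c))$,
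\[
|\Cov(f,f')|\lesssim (r/R)^{d/2}\,\|f\|\,\|f'\|.
\]
\end{corollary}

\begin{remark}\rm
(i) The isomorphism $\cA_\Delta/\cA_{\Delta^+}\cong\cW_\Delta$ says that the interaction neither creates nor destroys local fields. By (a), the leading behaviour carries no anomalous exponent and no logarithmic correction.

(ii) An observable with $\Delta(F)=\infty$ has correlations that decay faster than any power. An example is $\partial H/\partial\varphi(0)$, for which $P_RF=0$. We do not decide whether $\Delta(F)=\infty$ forces $P_RF=0$ for large $R$.

(iii) We give no rate in \eqref{limit}. The maps $\Phi_\Delta$ are constructed as limits, and we do not claim that $M_F\ne0$ for a prescribed $F$.
\end{remark}

Section \ref{sec:proof} contains the proof of Theorem \ref{T}. Steps 1 and 2 form the qualitative part. The compactness lemma compares one step of the map $P_RF\mapsto P_{KR}F$ with its Gaussian counterpart, and iteration gives the dimensions and their multiplicities. Steps 3 to 6 form the quantitative part. Applied to the flux $V'(u_i+\nabla_i\varphi)$, the qualitative result yields a Gaussian integration by parts formula with an algebraic error. This error is summable over dyadic scales, so the coefficients of $\Phi_\Delta(F)$ converge. The corollaries are proved in Section \ref{sec:cor}, and the two lemmas in the Appendix.

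\section{Proof of Theorem \ref{T}}\label{sec:proof}
In this section $R$ and $K$ are powers of two. We begin with two lemmas. The first is the counterpart for Gibbs measures of \cite[Lemma 2]{CGO}.

\begin{lemma}\label{L1}
For $f\in L^2(\cI_{2R})$ put $\bar f=\frac1R\sum_{r=2R+1}^{3R}P_rf$. For every $\varepsilon\in(0,1)$ there are linearly independent test functions $\omega_1,\dots,\omega_n$ supported in $B_4\setminus\overline B_1$, and a partition of $\R^n$ into finitely many cubes and the complement of their union, with the following property. Let $\xi_R=(X_R(\omega_k))_k$, and let $\cG_R$ be the finite $\sigma$-algebra generated by the cell that contains $\xi_R$. Then for all large $R$ and all $f\in L^2(\cI_{2R})$,
\begin{align}
\|\bar f-\langle\bar f\mid\cG_R\rangle\|&\le\varepsilon^2\|f\|,\label{comp1}\\
\|P_{3R}f\|&\le\|\langle f\mid\cG_R\rangle\|+\varepsilon\|f\|.\label{comp2}
\end{align}
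\end{lemma}

The second lemma concerns the free field. Fix a non-zero function $0\le\eta\in C_c^\infty(B_{1/2})$ that depends only on $|y|_*$, and a function $\chi\in C_c^\infty(B_6)$ equal to one on $B_5$. Define the test functions
\[
\alpha_j=\frac{\eta p_j}{\int\eta p_j^2},\qquad\beta_j=L(\chi p_j).
\]
Note that $\beta_j$ vanishes on $B_5$. By orthogonality and homogeneity of the $p_j$, for $h$ that is $L$-harmonic in $B_s$,
\begin{equation}\label{ab}
\int\alpha_j^{(s)}h=s^{\Delta_j}Y_j(h),\qquad
G*\beta_j^{(s)}=s^{-\Delta_j}\chi(\cdot/s)\,p_j .
\end{equation}
With colons denoting Wick products with respect to $\E$, we set
\[
U_I={:}\prod_jX(\alpha_j)^{I_j}{:}\,,\qquad
Q_I^{(s)}=\frac1{I!}\,{:}\prod_jX(\beta^{(s)}_j)^{I_j}{:}\,,\qquad Q_I=Q_I^{(1)}.
\]
Since $\E[X(\alpha_i)X(\beta_j)]=\delta_{ij}$ by \eqref{ab}, we have
\begin{equation}\label{biorth}
\E[U_IQ_{I'}]=\delta_{II'}.
\end{equation}

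\begin{lemma}\label{L2}
Let $f$ be a square integrable function of the $X(\kappa)$ with $\kappa$ supported in $B_4$. For $t>4$, let $\E_t$ be the conditional expectation given the $X(\kappa)$ with $\kappa$ supported outside $\overline B_t$. Then for $\Delta\in\cS$ and $s\ge1$,
\begin{align*}
\E[(\E_tf)^2]^{\frac12}&\le(4/t)^{\Delta^+}\E[f^2]^{\frac12}+C_\Delta\Big(\sum_{\Delta_I\le\Delta}\E[fQ_I]^2\Big)^{\frac12},\\
\E[fQ_I^{(s)}]&=s^{-\Delta_I}\E[fQ_I].
\end{align*}
The constant $C_\Delta$ does not depend on $t$.
\end{lemma}

Both lemmas are proved in the Appendix. On the lattice we use the coefficients
\[
c_I(f,R)=\langle f\,Q_{I,R}\rangle .
\]
For large $R$, the variable $U_{I,R}$ is $\cI_R$-measurable and $Q_{I,R}$ is $\cF(\Lambda_{3R}^c)$-measurable. Both are bounded in every $L^p$, $p<\infty$, uniformly in $R$. Moreover $Q_{I,sR}=(Q_I^{(s)})_R$.

\medskip
{\sc Proof of Theorem \ref{T}.} For given $\Delta\in\cS$ we write $J=\{I:\Delta_I\le\Delta\}$ and $c=(c_I)_{I\in J}$.

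\step{1}{Comparison with the free field across one scale}
Fix $\Delta\in\cS$ and $K\ge32$. We claim that there are numbers $\varepsilon_R\to0$ such that for all $f\in L^2(\cI_{2R})$ and $I\in J$,
\begin{align}
\|P_{KR}f\|&\le\big((16/K)^{\Delta^+}+\varepsilon_R\big)\|f\|+C_\Delta|c(f,R)|,\label{one1}\\
|c_I(f,KR)-K^{-\Delta_I}c_I(f,R)|&\le\varepsilon_R\|f\|.\label{one2}
\end{align}

Let $\|f\|\le1$ and fix $\varepsilon\in(0,1)$. The quantities $P_{KR}f$, $c(f,R)$ and $c(f,KR)$ depend on $f$ only through $P_{3R}f$. They are therefore unchanged if $f$ is replaced by $\bar f$. By \eqref{comp1} they change by $O(\varepsilon)$ if $\bar f$ is in turn replaced by $\sigma(\xi_R)=\langle\bar f\mid\cG_R\rangle$. Here $\sigma$ is constant on the cells of the partition, and $\|\sigma(\xi_R)\|\le1$.

The variable $\sigma(\xi_R)$ is $\cI_{4R}$-measurable. Hence \eqref{comp2}, at scale $KR/4$, gives
\[
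\|P_{KR}\,\sigma(\xi_R)\|\le\|\langle\sigma(\xi_R)\mid\cG_{KR/4}\rangle\|+\varepsilon .
\]

Now let $R\to\infty$. By (F3), the variables $\xi_R$, $\xi_{KR/4}$, $Q_{I,R}$ and $Q_{I,KR}$ converge jointly in law and with all moments. The limit $\xi$ of $\xi_R$ is a non-degenerate Gaussian vector, so each cell has positive limiting probability and a negligible boundary. Thus $\sigma$ stays in a bounded subset of a fixed finite-dimensional space. It follows that $\|\sigma(\xi_R)\|$, the norm on the right-hand side above, and the coefficients $c_I$ converge to their Gaussian analogues, uniformly in $\sigma$.

The test functions $\omega_k$ are supported in $B_4$, and the $\omega_k^{(K/4)}$ are supported outside $\overline B_{K/4}$. So the Gaussian analogue of the last norm is at most $\E[(\E_{K/4}\sigma(\xi))^2]^{1/2}$. Lemma \ref{L2}, with $t=K/4$ and $s=K$, now yields \eqref{one1} and \eqref{one2} with an error $O(\varepsilon)+o(1)$. Since $\varepsilon$ is arbitrary, the claim follows.

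\step{2}{Dimensions and multiplicities}
We show that $\Delta(F)$ exists in $\cS\cup\{\infty\}$, and that
\begin{equation}\label{codim}
\dim\big(\cA/\cA_{\Delta^+}\big)=|J|.
\end{equation}

Fix $\Delta\in\cS$ and $\gamma\in(\Delta,\Delta^+)$. Let $F$ be square integrable and $\cI_R$-measurable. Write $\cN(R)=\|P_RF\|$, which is non-increasing, and $c(R)=c(F,R)=c(P_RF,R)$. We apply Step 1 to $f=P_RF$. There is a constant $C_1$, independent of $K$, such that for $K$ large and $R\ge R_0(K)$,
\begin{align}
\cN(KR)&\le\tfrac12K^{-\gamma}\cN(R)+C_1|c(R)|,\qquad |c(R)|\le C_1\cN(R),\label{rec}\\
|c(KR)|&\ge K^{-\Delta}|c(R)|-C_1\varepsilon_R\cN(R).\label{rec2}
\end{align}

Put $\theta=K^{-\gamma}/(2C_1)$, and call the scale $R$ \emph{slow} for $F$ if $|c(R)|>\theta\cN(R)$. If $R$ is not slow, \eqref{rec} gives $\cN(KR)\le K^{-\gamma}\cN(R)$. If $R$ is slow, \eqref{rec} and \eqref{rec2} give
\[
\cN(KR)\le2C_1|c(R)|,\qquad|c(KR)|\ge\big(K^{-\Delta}-C_1\varepsilon_R/\theta\big)|c(R)|.
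\]
We require $K^{\gamma-\Delta}>2$, and take $R_0$ so large that $C_1\varepsilon_R/\theta\le\frac12K^{-\Delta}$ for $R\ge R_0$. Then for slow $R$ we have $|c(KR)|>K^{-\gamma}|c(R)|\ge\theta\cN(KR)$, so that $KR$ is slow as well.

Along the scales $K^jR$ there are thus two possibilities. Either no scale is slow, and $\cN(K^jR)\lesssim K^{-j\gamma}$. Or all scales are eventually slow, and $\cN(K^jR)\gtrsim|c(K^jR)|\ge K^{-j\Delta+o(j)}$. Since $\cN$ is monotone and $\gamma$ is arbitrary, we conclude that for every $\Delta\in\cS$,
\[
\limsup_{r\to\infty}\frac{-\log\cN(r)}{\log r}\le\Delta
\qquad\text{or}\qquad
\liminf_{r\to\infty}\frac{-\log\cN(r)}{\log r}\ge\Delta^+ .
\]
The $\liminf$ is non-negative. Hence $\Delta(F)$ exists. It is the least $\Delta$ for which the first alternative holds, or $\infty$ if there is none. By the triangle inequality, each $\cA_\Delta$ is a linear space.

To prove $\le$ in \eqref{codim}, let $E\subset\cA$ be a subspace of dimension $|J|+1$. Choose $R\ge R_0$ such that all its elements are $\cI_R$-measurable. For each $n$ there is $F_n\in E$ with $\|F_n\|=1$ and $c(F_n,K^nR)=0$. Since slowness persists, none of the scales $R,KR,\dots,K^nR$ is slow for $F_n$. Not being slow is a closed condition, so a limit point of $(F_n)$ has no slow scale $K^jR$. This is a non-zero element of $E\cap\cA_{\Delta^+}$.

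To prove $\ge$, let $F=\sum_{I\in J}a_IU_{I,R}$ with $a\ne0$. By (F3) and \eqref{biorth}, for large $R$ we have $|c(F,R)|\ge\frac12|a|$ and $\|F\|\le C_2|a|$, uniformly in $a$. The constant $C_2$ is independent of $K$, so we may assume $\theta C_2<\frac12$. Then $R$ is slow for $F$, and $F\notin\cA_{\Delta^+}$.

\step{3}{Linearisation of the flux}
We claim that for every $I$, all large $R$ and all $f\in L^2(\cI_R)$,
\begin{equation}\label{rate}
|c_I(f,2R)-2^{-\Delta_I}c_I(f,R)|\lesssim R^{-1/8}\|f\|.
\end{equation}

We first note that $(\frac d2)^+=\frac d2+1$, so $\cA/\cA_{d/2+1}$ has dimension $d+1$ by \eqref{codim}. The observables $1,\nabla_1\varphi(0),\dots,\nabla_d\varphi(0)$ are independent in this quotient. Indeed, let $F=b+v\cdot\nabla\varphi(0)\in\cA_{d/2+1}$. Then $b=\langle P_RF\rangle=0$, and \eqref{markov} gives $|\langle F\tau_xF\rangle|\lesssim|x|^{-d-1}$. For $w,w'\in C_c^\infty(\R^d)$ with disjoint supports it follows that
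\[
R^{-d}\sum_{x,x'}w(x/R)w'(x'/R)\langle\tau_xF\,\tau_{x'}F\rangle\to0 .
\]
By (F3) the limit equals $-\iint w(y)w'(y')(v\cdot\nabla)^2G(y-y')$. Hence $(v\cdot\nabla)^2G$ vanishes away from the origin, which forces $v=0$ because $d\ge2$.

Consequently there are $b\in\R^d$ and a matrix $A$ such that the observables
\[
g_i=V'(u_i+\nabla_i\varphi(0))-b_i-(A\nabla\varphi(0))_i
\]
belong to $\cA_{d/2+1}$. They have mean zero, are Lipschitz in $\nabla\varphi(0)$, and satisfy $\|P_\rho g_i\|\lesssim\rho^{-(d+1)/2}$. For large $\rho$ this implies
\begin{equation}\label{covg}
|\langle\tau_xP_\rho g_i\;\tau_{x'}P_\rho g_k\rangle|\lesssim(\rho+|x-x'|)^{-d-1}.
\end{equation}
Here we use the Cauchy--Schwarz inequality if $|x-x'|_*\le8\rho$. Otherwise we first apply \eqref{markov} with $r=|x-x'|_*/4$.

Let $\psi\in C_c^\infty(\R^d\setminus\overline B_4)$, and let $q$ be a polynomial in finitely many $X(\kappa)$ with smooth $\kappa$. Let $\partial_\psi$ be the derivation with $\partial_\psi X(\kappa)=\int\kappa\psi$. We next prove the approximate Gaussian integration by parts formula
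\begin{equation}\label{ibp}
\big|\big\langle f\,\big(X_R(L\psi)\,q_R-(\partial_\psi q)_R\big)\big\rangle\big|\lesssim R^{-1/8}\|f\|,\qquad f\in L^2(\cI_R).
\end{equation}
We do so first with $L_A=-\nabla\cdot A\nabla$ in place of $L$.

Set $\psi_R(x)=R^{1-d/2}\psi(x/R)$, so that $|\nabla\psi_R|_{\ell^2}\lesssim1$. The function $f$ does not depend on the heights in the support of $\psi_R$, and $\sum_x\nabla\psi_R(x)=0$. Integrating by parts in (F1) in the direction $\psi_R$ therefore gives
\[
\langle f\,\partial_{\psi_R}q_R\rangle=\Big\langle fq_R\Big(\sum_x\nabla\psi_R(x)\cdot A\nabla\varphi(x)+\Xi\Big)\Big\rangle,
\qquad\Xi=\sum_x\nabla\psi_R(x)\cdot\tau_xg .
\]
We have $\partial_{\psi_R}X_R(\kappa)=\int\kappa\psi+O(R^{-1})$. By summation by parts, the first sum on the right equals $X_R(\kappa_R)$, where $\kappa_R$ is a piecewise constant test function with $\|\kappa_R-L_A\psi\|_{L^2}\lesssim R^{-1}$. These two discrepancies contribute $O(R^{-1})\|f\|$. It remains to show that $|\langle fq_R\Xi\rangle|\lesssim R^{-1/8}\|f\|$.

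Let $\ell$ be an even integer comparable to $R^{1/2}$. Write $\Xi=\Xi_1+\Xi_2$, where $\Xi_1$ collects the sites $x$ whose first coordinate is at distance at least $\ell/4$ from $\ell\Z$. The first coordinate of any other site is at distance at least $\ell/4$ from $\ell\Z+\ell/2$. The two sums are handled in the same way, so we consider only $\Xi_1$.

Let $\pi$ round the first coordinate down to $\ell\Z$. Define $X'_R(\kappa)$ like $X_R(\kappa)$, but with $\varphi\circ\pi$ in place of $\varphi$, and let $q'_R$ be the corresponding polynomial. Then
\[
X_R(\kappa)-X_R'(\kappa)=\sum_xw(x)\nabla_1\varphi(x),
\]
where $|w|\lesssim\ell R^{-d/2-1}$ and $w$ is supported on $O(R^d)$ sites. By \eqref{conc} this difference is $O(\ell/R)$ in every $L^p$. Hence the truncation $\tilde q=q'_R\mathbf 1_{\{|q'_R|\le\ell^{1/4}\}}$ satisfies
\[
\|q_R-\tilde q\|_4\lesssim\ell/R+\ell^{-1/4}.
\]
Also $\|\Xi_1\|_4\lesssim1$, again by \eqref{conc}.

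The product $f\tilde q$ depends only on the sites in $\Lambda_{R+1}$ and on those with first coordinate in $\ell\Z$. Let $\rho$ be a small fixed multiple of $\ell$. Then for every $x$ that contributes to $\Xi_1$, the set $x+\Lambda_\rho$ avoids all these sites. So in $\langle f\tilde q\,\Xi_1\rangle$ we may replace each $\tau_xg$ by $\tau_xP_\rho g$. By \eqref{covg}, the resulting sum $\tilde\Xi_1$ satisfies $\|\tilde\Xi_1\|^2\lesssim\ell^{-1}$. Altogether,
\[
|\langle fq_R\Xi_1\rangle|\le\big(\|q_R-\tilde q\|_4\|\Xi_1\|_4+\ell^{1/4}\|\tilde\Xi_1\|\big)\|f\|\lesssim R^{-1/8}\|f\| .
\]

This proves \eqref{ibp} with $L_A$. Taking $f=1$ and $q=X(\kappa)$, and using (F3), we find $\int\kappa\,(G*L_A\psi)=\int\kappa\psi$ for all smooth test functions $\kappa$. Thus $G*L_A\psi-\psi$ is constant. Hence $L_A\psi=L\psi$, and \eqref{ibp} holds as stated.

Finally, by \eqref{ab},
\[
\beta_j^{(2)}-2^{-\Delta_j}\beta_j=L\psi_j,\qquad\psi_j=2^{-\Delta_j}\big(\chi(\cdot/2)-\chi\big)p_j,
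\]
and $\psi_j$ vanishes on $B_5$. Wick products are multilinear. So $Q_I^{(2)}-2^{-\Delta_I}Q_I$ is a finite linear combination of Wick products, each containing a factor $X(L\psi_j)$. Such a product equals $X(L\psi_j)q-\partial_{\psi_j}q$, where $q$ is the Wick product of the remaining factors. Therefore \eqref{rate} follows from \eqref{ibp}.

\step{4}{Construction of $\Phi_\Delta$}
Let $F\in\cA_\Delta$, so that $\cN(R)\lesssim R^{-\Delta+1/16}$. Applying \eqref{rate} to $P_RF$ gives, for every $I$,
\begin{equation}\label{incr}
\big|(2R)^{\Delta_I}c_I(2R)-R^{\Delta_I}c_I(R)\big|\lesssim R^{\Delta_I-\Delta-1/16}.
\end{equation}
We distinguish three cases.
\begin{itemize}
\item If $\Delta_I=\Delta$, then $R^\Delta c_I(R)$ converges to a limit $a_I$.
\item If $\Delta_I>\Delta$, then $\Delta_I\ge\Delta+\frac12$, and we sum \eqref{incr} over the scales below $R$.
\item If $\Delta_I<\Delta$, then $R^{\Delta_I}|c_I(R)|\lesssim R^{\Delta_I}\cN(R)\to0$, and we sum \eqref{incr} over the scales from $R$ upwards.
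\end{itemize}
Setting $a_I=0$ for $\Delta_I\ne\Delta$, we obtain in all cases
\begin{equation}\label{coef}
R^\Delta c_I(R)=a_I+O(R^{-1/16}).
\end{equation}

Define $\Phi_\Delta(F)=\sum_Ia_IY^I\in\cW_\Delta$. This is linear in $F$. Inserting \eqref{coef} in \eqref{rec} and iterating gives
\begin{equation}\label{sharp}
\cN(R)\lesssim R^{-\Delta}.
\end{equation}
If $\Phi_\Delta(F)=0$, the same iteration gives $\Delta(F)>\Delta$, that is, $F\in\cA_{\Delta^+}$. If $\Phi_\Delta(F)\neq0$, then $\cN(R)\gtrsim|c(R)|\gtrsim R^{-\Delta}$. So the kernel of $\Phi_\Delta$ is $\cA_{\Delta^+}$.

By \eqref{codim}, applied to $\Delta$ and (if $\Delta>0$) to its predecessor in $\cS$, the spaces $\cA_\Delta/\cA_{\Delta^+}$ and $\cW_\Delta$ have the same dimension. Hence $\Phi_\Delta$ is onto.

\step{5}{Higher moments}
We show that for $F\in\cA_\Delta$ and $2<p<\infty$,
\begin{equation}\label{Lp}
\|P_RF\|_p\lesssim R^{-\Delta}.
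\end{equation}
Together with Step 4 and monotonicity in the radius, this completes the proof of (a).

Choose $\Delta'\in\cS$ with $\Delta'>(p-1)\Delta$. For $\cI_R$-measurable $f$ put
\[
\Pi_Rf=\sum_{\Delta_I\le\Delta'}c_I(f,R)\,U_{I,R},\qquad T_Rf=P_{KR}(f-\Pi_Rf).
\]
Then $\|\Pi_Rf\|_{2p}\le C\|f\|$, so $T_R$ has norm at most $C$ on $L^{2p}(\cI_R)$. Here and below $C$ does not depend on $K$ or $R$.

By (F3) and \eqref{biorth}, $|c_I(f-\Pi_Rf,R)|\le o(1)\|f\|$ for $\Delta_I\le\Delta'$. Hence \eqref{one1}, used with $\Delta'$, shows that $T_R$ has norm at most $CK^{-\Delta'}$ on $L^2(\cI_R)$ once $R$ is large in terms of $K$. By the Riesz--Thorin theorem its norm on $L^p(\cI_R)$ is at most $CK^{-\Delta'/(p-1)}$. For large $K$ this is at most $\frac12K^{-\Delta}$. Taking $f=P_RF$, we get
\[
\|P_{KR}F\|_p\le\tfrac12K^{-\Delta}\|P_RF\|_p+C\cN(R).
\]
Now \eqref{Lp} follows from \eqref{sharp} by iteration.

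\step{6}{Correlation functions}
For $F\in\cA_\Delta$ let $U_F=\sum_Ia_IU_I$ and $f_R=R^\Delta P_RF-U_{F,R}$. This function is $\cI_R$-measurable, and by \eqref{Lp} it is bounded in every $L^p$. By \eqref{coef}, \eqref{biorth} and (F3), we have $c_I(f_R,R)\to0$ for \emph{every} $I$.

We apply \eqref{one1} with $K=32$ and an arbitrary $\Delta'\in\cS$. This gives
\[
\limsup_{R\to\infty}\|P_{32R}f_R\|\le2^{-\Delta'}\sup_R\|f_R\|.
\]
Letting $\Delta'\to\infty$ and using H\"older's inequality, we conclude that
\begin{equation}\label{approx}
\|P_{32R}(R^\Delta F-U_{F,R})\|_p\to0\qquad\text{for all }p<\infty .
\end{equation}

In the setting of (b), fix $t_0>0$ so small that the balls $y_k+B_{70t_0}$ are disjoint from each other and from the supports of the $\kappa_l$. Let $R$ be the power of two in $[t_0N,2t_0N)$. It suffices to prove \eqref{limit} along subsequences on which $R/N$ converges to some $t$. Let $\Theta=\prod_lX_N(\kappa_l)$. We use \eqref{markov} with $r=32R$, then \eqref{approx}, and then \eqref{markov} again. This yields
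\[
R^{\sum_kD_k}\Big\langle\Theta\prod_k\tau_{x_k}F_k\Big\rangle=\Big\langle\Theta\prod_k\tau_{x_k}U_{F_k,R}\Big\rangle+o(1).
\]
We have $\tau_{x_k}X_R(\alpha_j)=X_N\big(\alpha_j^{(R/N)}(\cdot-x_k/N)\big)$. By (F3), the right-hand side thus converges to the corresponding Gaussian expectation, formed with the test functions $\alpha_j^{(t)}(\cdot-y_k)$.

We expand this expectation by Wick's theorem. There are no contractions within one $U_{F_k}$. Each remaining contraction integrates $\alpha_j^{(t)}(\cdot-y_k)$ against a function that is $L$-harmonic in $y_k+B_t$. By \eqref{ab} this amounts to applying $t^{\Delta_j}Y_j$ at $y_k$. The limit is therefore $t^{\sum_kD_k}$ times the right-hand side of \eqref{limit}. Since $R/N\to t$, this proves \eqref{limit}.\qed

\section{Proof of Corollaries \ref{C1} and \ref{C2}}\label{sec:cor}
{\sc Proof of Corollary \ref{C1}.} We have $\Phi_0(F)=\langle F\rangle$, so $F-\langle F\rangle\in\cA_{d/2}$. The space $\cW_{d/2}$ consists of the first derivatives of the field. We define $v_F$ by $\Phi_{d/2}(F-\langle F\rangle)=v_F\cdot\nabla$. The expansion in (i) is then \eqref{limit} with $n=2$ and $N=|x|$, applied along subsequences on which $x/|x|$ converges.

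Let $F=\nabla_i\varphi(0)$. By \eqref{limit},
\[
N^{d/2}\big\langle\nabla_i\varphi(\lfloor Ny\rfloor)X_N(\kappa)\big\rangle\to v_F\cdot\nabla(G*\kappa)(y),
\]
locally uniformly outside the support of $\kappa$. We integrate against a smooth function with compact support there and compare with (F3). This gives $v_F\cdot\nabla(G*\kappa)=\partial_i(G*\kappa)$ outside the support of $\kappa$. Taking $\kappa=\beta_j$ with $m_j=1$ and using \eqref{ab}, we find $v_F=e_i$.

For (ii), note that $\mu$ is invariant under $\varphi\mapsto-\varphi$ when $u=0$. Hence for even $F$ we have $c_I(F,R)=0$ whenever $Y^I$ has odd degree. All monomials with $0<\Delta_I<d$ have degree one, so $F-\langle F\rangle\in\cA_d$ by Theorem \ref{T}(b). The monomials of dimension $d$ and even degree are the products of two first derivatives. Thus $\Phi_d(F-\langle F\rangle)$ is a quadratic form in the gradient, with a symmetric matrix $M_F$. The expansion follows from \eqref{limit} and Wick's rule.

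Given a symmetric matrix $M$, surjectivity provides $F\in\cA_d$ whose image is the corresponding quadratic form. The even part of $F$ lies in $\cA_d$ and has the same image. For $M=\bar a$, the trace in (ii) is the squared Frobenius norm of $\bar a^{1/2}\nabla^2G(x)\bar a^{1/2}$, which is comparable to $|x|^{-2d}$.\qed

\medskip
{\sc Proof of Corollary \ref{C2}.} It suffices to show $\|P_Rf\|\lesssim(r/R)^{d/2}\|f\|$ when $\langle f\rangle=0$. We use the notation of Step 2 with $F=f$, $\Delta=\frac d2$ and $\gamma=\frac{d+1}2$. After increasing $r$ by a bounded factor, we may assume that it is a large power of two.

The coefficient of the constant monomial vanishes. Iterating \eqref{rate} a fixed number of times therefore gives, for dyadic $\rho\ge r$,
\[
|c(K\rho)|\le K^{-d/2}|c(\rho)|+C\rho^{-1/8}\cN(\rho).
\]
Set $z_j=K^{jd/2}\max\{\cN(K^jr),\,2C_1K^{d/2}|c(K^jr)|\}$. The last inequality and \eqref{rec} give $z_{j+1}\le(1+CK^{-j/8})z_j$ and $z_0\lesssim\|f\|$. So $z_j\lesssim\|f\|$ for all $j$, and the claim follows from the monotonicity of $\cN$.\qed

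\section{Appendix}
{\sc Proof of Lemma \ref{L1}.} By density we may assume that $f$ is bounded. We write $D$ for the gradient with respect to the heights, and $|Dh|$ for its $\ell^2$ norm. The main point is the Caccioppoli inequality
\begin{equation}\label{cacc}
\langle|D\bar f|^2\rangle\lesssim R^{-2}\|f\|^2 .
\end{equation}

For integers $r\ge2R$ let $f_r=P_rf$. By (F1), this is a bounded function of the heights on $\partial\Lambda_r\subset\Lambda_{r+1}$, invariant under the addition of constants. In the identity $f_{r+1}=P_{r+1}f_r$, all the arguments of $f_r$ are integrated out. So $f_{r+1}$ is $C^1$, and for $\psi$ supported on $\partial\Lambda_{r+1}$,
\[
\partial_\psi f_{r+1}=-\Cov\big(f_r,\ \partial_\psi H_{\Lambda_{r+1}}\bigm|\cF(\Lambda_{r+1}^c)\big).
\]
The function $\partial_\psi H_{\Lambda_{r+1}}$ is a sum of terms $\pm\psi(y)V'(u_i+\nabla_i\varphi)$, one for each bond joining a site $y\in\partial\Lambda_{r+1}$ to $\Lambda_{r+1}$. Since $V''$ is bounded, (F2) shows that its conditional variance is $\lesssim|\psi|_{\ell^2}^2$. Hence $|Df_{r+1}|^2\lesssim\Var(f_r\mid\cF(\Lambda_{r+1}^c))$, and
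\[
\langle|Df_{r+1}|^2\rangle\lesssim\|f_r\|^2-\|f_{r+1}\|^2 .
\]
The sets $\partial\Lambda_r$ are disjoint, so $|D\bar f|^2=R^{-2}\sum_{r=2R+1}^{3R}|Df_r|^2$. The resulting sum telescopes, which proves \eqref{cacc}.

We turn to \eqref{comp1}. Let $M$ be a large power of two and let $R\ge M$. Let $S_0,\dots,S_n$ be the half-open cubes of the grid $M^{-1}\Z^d$ that meet $\{2\le|y|_*\le\frac72\}$. Their closures lie in $B_4\setminus\overline B_1$, and the lattice cubes $RS_k\cap\Z^d$ cover the sites on which $\bar f$ depends. Put $\omega_k=M^d(\mathbf 1_{S_k}-\mathbf 1_{S_0})$ for $1\le k\le n$. The $k$-th component of $\xi_R$ is then $R^{d/2-1}$ times the difference between the averages of $\varphi$ on $RS_k$ and on $RS_0$.

Let $\Lambda$ be the smallest box containing $\Lambda_{4R}$. For $\psi:\Lambda\to\R$, let $\psi_0$ be its average on $RS_0$. Poincar\'e's inequality in each cube, together with $d\ge2$, gives
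\begin{equation}\label{poinc}
\sum_k\sum_{x\in RS_k}|\psi(x)-\psi_0|^2\lesssim\frac{R^2}{M^2}\,\mathfrak q(\psi),
\qquad\mathfrak q(\psi)=\lambda\sum_\Lambda|\nabla\psi|^2+|\xi_R(\psi)|^2 .
\end{equation}
The implicit constant does not depend on $M$. The components of $D\bar f$ sum to zero, so \eqref{poinc} implies $|D\bar f|_{\mathfrak q}^2\lesssim(R/M)^2|D\bar f|^2$.

Partition $[-T,T)^n$ into cubes of diameter at most one. Let $\Gamma$ be one of them, with centre $\xi_\Gamma$. Consider the law of $\varphi|_\Lambda$ conditioned on the convex event $\{\xi_R\in\Gamma\}$. Reweighting it by $\exp(-\frac12|\xi_R-\xi_\Gamma|^2)$ changes its density by a factor between $e^{-1}$ and $e$. The reweighted measure satisfies (F2) with the form $\mathfrak q$ of \eqref{poinc}. Hence
\[
\Var(\bar f\mid\xi_R\in\Gamma)\lesssim\frac{R^2}{M^2}\big\langle|D\bar f|^2\bigm|\xi_R\in\Gamma\big\rangle .
\]
By \eqref{cacc}, the cubes together contribute $\lesssim M^{-2}\|f\|^2$ to $\|\bar f-\langle\bar f\mid\cG_R\rangle\|^2$.

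The remaining cell $E=\{\xi_R\notin[-T,T)^n\}$ contributes at most $\langle\bar f^2\mathbf 1_E\rangle$. We have $\mu(E)\le C_MT^{-2}$ uniformly in $R$. By (F2), Poincar\'e's inequality in $\Lambda$, and \eqref{cacc},
\[
\Ent(\bar f^2)\lesssim R^2\langle|D\bar f|^2\rangle\lesssim\|f\|^2 .
\]
We apply the entropy inequality $\langle\bar f^2h\rangle\le\Ent(\bar f^2)+\langle\bar f^2\rangle\log\langle e^h\rangle$ with $h=\mathbf 1_E\log(1/\mu(E))$. Since $\langle e^h\rangle\le2$, this gives
\[
\langle\bar f^2\mathbf 1_E\rangle\lesssim\frac{\|f\|^2}{\log(1/\mu(E))} .
\]
Choosing first $M$ and then $T$ large proves \eqref{comp1}.

For \eqref{comp2}, let $s\ge0$ be given by $s^2=\langle f\bar f\rangle=\frac1R\sum_{r=2R+1}^{3R}\|f_r\|^2$. Then $\|P_{3R}f\|\le s$ and $\|\bar f\|\le s$. By \eqref{comp1},
\[
s^2\le\big\langle f\,\langle\bar f\mid\cG_R\rangle\big\rangle+\varepsilon^2\|f\|^2\le s\,\|\langle f\mid\cG_R\rangle\|+\varepsilon^2\|f\|^2 .
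\]
This implies $s\le\|\langle f\mid\cG_R\rangle\|+\varepsilon\|f\|$, and hence \eqref{comp2}.\qed

\medskip
{\sc Proof of Lemma \ref{L2}.} After a linear change of coordinates, $|\cdot|_*$ is the Euclidean norm and $L$ is a multiple of the Laplacian. Let $\mathfrak i_r$ be the closed linear span of the $X(\kappa)$ with $\kappa$ supported in $B_r$. Let $\mathfrak o_r$ be the corresponding span for $\kappa$ supported outside $\overline B_r$.

Let $\nu_j^r$ be the surface measure on $\partial B_r$ weighted by $p_j$. It has total mass zero and finite energy. Its potential $G*\nu_j^r$ is, up to a positive factor depending only on $j$, equal to
\[
r\,p_j(y)\ \text{ in }B_r,\qquad r\,(r/|y|)^{2m_j+d-2}p_j(y)\ \text{ outside }B_r .
\]
Let $Z_j^r$ be $X(\nu_j^r)$, normalised to have variance one. It lies in $\mathfrak i_r\cap\mathfrak o_r$, being a limit of smoothed layers from either side. The formula for the potential gives
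\[
\E[Z_i^rZ_j^t]=\delta_{ij}(r/t)^{\Delta_j}\qquad(r\le t).
\]

Let $t>4$ and let $\kappa$ be supported outside $\overline B_t$. Then $G*\kappa$ is harmonic in $B_t$, and its expansion in the $p_j$ converges smoothly near $\overline B_4$. So the projection of $X(\kappa)$ onto $\mathfrak i_4$ lies in the closed span of the $Z_j^4$. Equivalently, any element of $\mathfrak i_4$ that is orthogonal to all $Z_j^4$ is orthogonal to $\mathfrak o_t$. Moreover, the potentials of $\nu_j^4$ and $\nu_j^t$ are proportional outside $B_t$. Hence the projection of $Z_j^4$ onto $\mathfrak o_t$ is $(4/t)^{\Delta_j}Z_j^t$.

Conditional expectation given a Gaussian subspace acts on a Wick product by projecting each factor \cite[Chapter 4]{J}. Let $h_I^r$ be the normalised Wick monomials in the $Z_j^r$; for fixed $r$ they are orthonormal. The chaos expansion of $f$ then gives
\begin{equation}\label{svd}
\E_tf=\sum_I(4/t)^{\Delta_I}\,\E[fh_I^4]\,h_I^t .
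\end{equation}

By \eqref{ab}, for $s\ge1$ the potential of $\beta_j^{(s)}$ equals $s^{-\Delta_j}p_j$ in $B_4$. So the projection of $X(\beta_j^{(s)})$ onto $\mathfrak i_4$ is $s^{-\Delta_j}$ times a fixed non-zero multiple of $Z_j^4$. It follows that
\[
\E[fQ_I^{(s)}]=s^{-\Delta_I}b_I\,\E[fh_I^4],
\]
with constants $b_I\ne0$ that do not depend on $s$. This proves the second assertion. The first follows by splitting \eqref{svd} into the terms with $\Delta_I\le\Delta$ and those with $\Delta_I\ge\Delta^+$.\qed

\end{document}
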